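\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[a4paper,text={15.5cm,25.2cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cl}{C^{*}_{\lambda}}
\newcommand{\Cu}{C^{*}_{u}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On the invariant uniform Roe algebra of a non-exact group}
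\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a countable group $\G$, acting on its uniform Roe algebra $\Cu(\G)$ by right translations. We prove that the identity
\[
\Cu(\G)^{\G}\otimes S=(\Cu(\G)\otimes S)^{\G},
\]
required for all operator spaces $S\subseteq\K(H)$, forces $\G$ to be exact. It therefore characterises the approximation property among all countable groups, and the exactness hypothesis can be removed from theorems of Zacharias and of Katsura and Uuye. We also construct a finitely presented torsion-free group for which $\Cu(\G)^{\G}$ is not separable. This disproves the conjecture that every countable group has Roe's invariant translation approximation property.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups are countable and discrete, operator spaces are norm closed, $\otimes$ is the minimal tensor product, and $H$ is a separable Hilbert space of infinite dimension.

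For a group $\G$, we write $T(s,t)=\langle T\delta_{t},\delta_{s}\rangle$ for the entries of an operator $T$ on $l^{2}\G$. The same notation is used for operators on $l^{2}\G\otimes V$, whose entries lie in $\B(V)$. A matrix has \emph{finite width} if there is a finite set $F\subseteq\G$ such that its $(s,t)$-entry vanishes whenever $st^{-1}\notin F$. The \emph{uniform Roe algebra} $\Cu(\G)$ is the norm closure of the operators of finite width in $\B(l^{2}\G)$.

The left regular representation $\lambda$ generates the reduced group $C^{*}$-algebra $\Cl(\G)$ and the group von Neumann algebra $L(\G)$. The right regular representation $\rho$ gives an action $\Ad(\rho)$ of $\G$ on $\Cu(\G)$. Since $L(\G)=\rho(\G)'$, its fixed points satisfy
\[
\Cl(\G)\subseteq\Cu(\G)^{\G}=\Cu(\G)\cap L(\G).
\]

\begin{defn}[{Roe \cite[11.5.3]{Roe}}]
A group for which $\Cl(\G)=\Cu(\G)^{\G}$ is said to have the \emph{invariant translation approximation property} (ITAP).
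\end{defn}

Roe verified the ITAP for amenable groups and for free groups. Zacharias \cite{Zac} extended this to all groups with the \emph{approximation property} (AP) of Haagerup and Kraus \cite{HK}. These are the groups for which the constant function $1$ is a weak$^{*}$ limit of finitely supported functions in the space of Herz--Schur multipliers. They are \emph{exact}, meaning that $\Cl(\G)$ is an exact $C^{*}$-algebra (see \cite{HK} and \cite[Section 12.4]{BO}).

The AP is detected by allowing coefficients in an operator space $S$, on which $\G$ acts trivially. There are inclusions
\begin{equation}\label{eq chain}
\Cl(\G)\otimes S\subseteq\Cu(\G)^{\G}\otimes S\subseteq(\Cu(\G)\otimes S)^{\G},
\end{equation}
and Zacharias asked whether the second is always an equality. Katsura and Uuye showed that it is not. Their theorem, together with his, reads as follows.

\begin{thm}[{Zacharias \cite[Theorem 3.2]{Zac}, Katsura--Uuye \cite[Theorem 1.7]{KU}}]\label{thm KU}
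For an \emph{exact} group $\G$, the following conditions are equivalent:
\begin{enumerate}
\item\label{it AP} $\G$ has the AP;
\item\label{it K} $\Cu(\G)^{\G}\otimes S=(\Cu(\G)\otimes S)^{\G}$ for every operator space $S\subseteq\K(H)$;
\item $\Cu(\G)^{\G}\otimes S=(\Cu(\G)\otimes S)^{\G}$ for every operator space $S\subseteq\B(H)$;
\item $\Cl(\G)\otimes S=(\Cu(\G)\otimes S)^{\G}$ for every operator space $S\subseteq\K(H)$;
\item\label{it last} $\Cl(\G)\otimes S=(\Cu(\G)\otimes S)^{\G}$ for every operator space $S\subseteq\B(H)$.
\end{enumerate}
\end{thm}

Permanence properties of the ITAP were later studied by Uuye and Zacharias \cite{UZ}. Chung \cite{Chu} has recently proved an $l^{p}$ version of Theorem~\ref{thm KU}, again for exact groups. This leaves two questions. A positive answer to the second is stated as a conjecture in \cite{KU}.

\begin{ques}\label{ques}\leavevmode
\begin{enumerate}[(i)]
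\item Does Theorem~\ref{thm KU} hold without the exactness hypothesis?
\item Does every group have the ITAP?
\end{enumerate}
\end{ques}

We answer both. For the first the answer is yes, so the identity proposed by Zacharias holds precisely for the groups with the AP.

\begin{thm}\label{thm main}
If $\G$ is not exact, then there is an operator space $S\subseteq\K(H)$ with
\[
(\Cu(\G)\otimes S)^{\G}\not\subseteq L(\G)\otimes S.
\]
Consequently, conditions \eqref{it AP}--\eqref{it last} of Theorem~\ref{thm KU} are equivalent for \emph{every} countable group.
\end{thm}

For the second the answer is no.

\begin{thm}\label{thm ITAP}
There is a finitely generated, recursively presented, torsion-free group $\G$ such that $\Cu(\G)^{\G}$ contains a closed subspace isomorphic to $l^{\infty}$. In particular, $\Cu(\G)^{\G}$ is not separable and $\G$ does not have the ITAP.
\end{thm}

\begin{cor}\label{cor fp}
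There is a finitely presented torsion-free group $\G$ for which $\Cu(\G)^{\G}$ is not separable.
\end{cor}

Both proofs use the fact that the finite width approximants of an invariant operator need not be invariant. They may depend on choices that cannot be made equivariantly, such as a direction towards a base point. This device is familiar from the work of Pytlik and Szwarc \cite{PS} and of Bo\.zejko and Fendler \cite{BF} on uniformly bounded representations.

The groups in Theorem~\ref{thm ITAP} and Corollary~\ref{cor fp} are not exact. We do not decide whether every exact group has the ITAP; see Remark~\ref{rem exact}.

\section{Proof of the Main Theorem (\ref{thm main})}

\subsection{Realisations}

We first reduce the theorem to a comparison of two seminorms on the finitely supported functions $\nu\colon\G\to\mathbb C$.

\begin{defn}
A \emph{realisation} of $\nu$ on a nonzero finite dimensional Hilbert space $V$ is a triple $(z,\xi,\eta)$, where $z\in\Cu(\G)\otimes\B(V)$ has finite width, $\xi,\eta\in l^{2}\G\otimes V$, and
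\begin{equation}\label{eq real}
\big\langle(\lambda(g)\otimes z(s,t))\xi,\eta\big\rangle=
\begin{cases}\nu(g)&\text{if }g=st^{-1},\\0&\text{otherwise}\end{cases}
\qquad(g,s,t\in\G).
\end{equation}
Its \emph{cost} is $\|z\|\,\|\xi\|\,\|\eta\|$. It is \emph{invariant} if $z$ is a finite sum $\sum_{g}\lambda(g)\otimes z_{g}$. We write $\|\nu\|_{u}$ for the infimum of the costs of all realisations of $\nu$, and $\|\nu\|_{\inv}$ for the infimum over the invariant ones.
\end{defn}

For $a,b>0$, replacing $(z,\xi,\eta)$ by $(z/ab,a\xi,b\eta)$ changes neither $\nu$ nor the cost. Thus a realisation of cost $c$ can be normalised so that $\|z\|\le1$ and $\|\xi\|^{2}=\|\eta\|^{2}=c$. The direct sum of two realisations realises the sum of the two functions. It follows that $\|\cdot\|_{u}$ and $\|\cdot\|_{\inv}$ are seminorms. As $(\lambda(g),\delta_{e},\delta_{g})$ realises $\delta_{g}$, we have
\begin{equation}\label{eq l1}
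\|\nu\|_{u}\le\|\nu\|_{\inv}\le\|\nu\|_{1}.
\end{equation}
Note also that an invariant realisation satisfies $\langle z\xi,\eta\rangle=\sum_{g}\nu(g)$.

The next proposition is in the spirit of Kraus's construction \cite{Kra} of subspaces of $\K(H)$ for which the slice map property fails.

\begin{prop}\label{prop criterion}
Suppose that $(\nu_{k})_{k\ge1}$ is a sequence of finitely supported functions on $\G$ that is Cauchy for $\|\cdot\|_{\inv}$ and satisfies
\[
\|\nu_{k}\|_{u}\to0,\qquad\sum_{g}\nu_{k}(g)\to1.
\]
Then $(\Cu(\G)\otimes S)^{\G}\not\subseteq L(\G)\otimes S$ for some operator space $S\subseteq\K(H)$.
\end{prop}

\begin{proof}
Passing to a subsequence, assume that $\|\nu_{k}-\nu_{k-1}\|_{\inv}<8^{-k}$ and $\|\nu_{k}\|_{u}<8^{-k}$ for $k\ge2$. Put $\nu_{0}=0$. For $k\ge1$, choose an invariant realisation $(x_{k},\xi_{k},\eta_{k})$ of $\nu_{k}-\nu_{k-1}$ on a space $V_{k}$, and a realisation $(z_{k},\xi'_{k},\eta'_{k})$ of $\nu_{k}$ on a space $V'_{k}$. By rescaling, we arrange that all six of these elements have norm at most $2^{-k}$ when $k\ge2$.

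Identify $H$ with $\bigoplus_{k}(V_{k}\oplus V'_{k})$ and set
\[
x=\sum_{k}x_{k}\in\Cl(\G)\otimes\K(H),\qquad
\xi=\sum_{k}(\xi_{k}+\xi'_{k}),\qquad
\eta=\sum_{k}(\eta_{k}+\eta'_{k}).
\]
Let $\omega=\langle\,\cdot\,\xi,\eta\rangle$, and define
\[
S=\{b\in\K(H)\mid\omega(\lambda(g)\otimes b)=0\text{ for all }g\in\G\}.
\]
For $b\in S$, the functional $a\mapsto\omega(a\otimes b)$ is normal and vanishes on $\lambda(\G)$, so it vanishes on $L(\G)$. Hence $\omega$ vanishes on $L(\G)\otimes S$. On the other hand, $\omega(x)=\lim_{k}\sum_{g}\nu_{k}(g)=1$. So $x\notin L(\G)\otimes S$.

Now consider $y_{k}=x_{1}+\dots+x_{k}-z_{k}$. By \eqref{eq real}, the number $\omega(\lambda(g)\otimes y_{k}(s,t))$ is zero if $g\ne st^{-1}$, and otherwise it equals
\[
\sum_{j=1}^{k}(\nu_{j}-\nu_{j-1})(g)-\nu_{k}(g)=0.
\]
Thus all entries of $y_{k}$ belong to $S$. We also have $y_{k}\in\Cu(\G)\otimes\B(H_{k})$ for a finite dimensional subspace $H_{k}\subseteq H$. Expanding $y_{k}$ in a basis of $\B(H_{k})$ that extends a basis of $S\cap\B(H_{k})$, we see that $y_{k}\in\Cu(\G)\otimes S$. Since $y_{k}\to x$ in norm and $x$ is invariant, $x\in(\Cu(\G)\otimes S)^{\G}$.
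\end{proof}

\subsection{Two Estimates}

We write $e_{s,t}$ for matrix units, and $\lambda(\nu)=\sum_{g}\nu(g)\lambda(g)$.

\begin{lem}\label{lem inv}
Let $X\subseteq\G$ be finite, let $w\in\B(l^{2}X)$, and let $v\in l^{2}X$ be a real unit vector. Then the function
\[
\nu(g)=\sum_{s,t\in X,\ st^{-1}=g}w(s,t)v(s)v(t)
\]
satisfies $\|\nu\|_{\inv}\le\|w\|$.
\end{lem}

\begin{proof}
Take $V=l^{2}X$, and put
\[
z=\sum_{s,t\in X}w(s,t)\,\lambda(st^{-1})\otimes e_{s,t},\qquad\xi=\sum_{t\in X}v(t)\,\delta_{t}\otimes\delta_{t}.
\]
Since $\langle(\lambda(g)\otimes e_{s,t})\xi,\xi\rangle=v(s)v(t)\langle\delta_{gt},\delta_{s}\rangle$, the triple $(z,\xi,\xi)$ is an invariant realisation of $\nu$. The unitary $\sum_{s}\lambda(s)\otimes e_{s,s}$ conjugates $1\otimes w$ to $z$, so the cost is $\|w\|$.
\end{proof}

The second estimate uses a splitting into a row part and a column part, as in the theory of Littlewood functions (cf.\ \cite{BF}).

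\begin{lem}\label{lem u}
If $\mu$ is a finitely supported symmetric probability measure on $\G$, then
\[
\|\mu\|_{u}\le2\|\lambda(\mu)\|^{1/2}.
\]
\end{lem}

\begin{proof}
Fix $r>\|\lambda(\mu)\|$ and a strictly positive $h_{0}\in l^{2}\G$. The function $h=\sum_{j\ge0}r^{-j}\lambda(\mu)^{j}h_{0}$ is strictly positive and satisfies $\lambda(\mu)h\le rh$. Therefore
\begin{equation}\label{eq split}
\sum_{t:\ h(t)\ge h(s)}\mu(st^{-1})\le\frac{1}{h(s)}\sum_{t}\mu(st^{-1})h(t)\le r\qquad(s\in\G).
\end{equation}

Let $V$ have an orthonormal basis indexed by the support of $\mu$ and one further symbol $0$. For $g=st^{-1}$ in the support of $\mu$, put
\[
z(s,t)=\mu(g)^{1/2}e_{0,g}\ \text{ if }h(t)\ge h(s),\qquad
z'(s,t)=\mu(g)^{1/2}e_{g,0}\ \text{ if }h(t)<h(s).
\]
All other entries of $z$ and $z'$ are zero. The matrices $zz^{*}$ and $z'^{*}z'$ are diagonal. By \eqref{eq split} and the symmetry of $\mu$, their diagonal entries have norm at most $r$. So $\|z\|,\|z'\|\le r^{1/2}$.

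Define unit vectors
\[
\xi=\sum_{g}\mu(g)^{1/2}\,\delta_{g^{-1}}\otimes\delta_{g},\qquad
\eta=\xi'=\delta_{e}\otimes\delta_{0},\qquad
\eta'=\sum_{g}\mu(g)^{1/2}\,\delta_{g}\otimes\delta_{g}.
\]
Both $\langle(\lambda(g')\otimes e_{0,g})\xi,\eta\rangle$ and $\langle(\lambda(g')\otimes e_{g,0})\xi',\eta'\rangle$ equal $\mu(g)^{1/2}$ if $g'=g$, and vanish otherwise. Hence $(z\oplus z',\xi\oplus\xi',\eta\oplus\eta')$ realises $\mu$, at a cost of at most $2r^{1/2}$.
\end{proof}

\subsection{Non-exact Groups}

By Ozawa's theorem \cite[Theorem 3]{Oza}, $\G$ is exact if and only if, for every finite $F\subseteq\G$ and $\eps>0$, there is a positive definite kernel $k$ on $\G$ of finite width with $|1-k(s,t)|\le\eps$ whenever $st^{-1}\in F$.

Sako \cite{Sak} showed that operator norm localisation fails for non-exact groups. We need a version of this with nonnegative matrices, so we include a proof. For $U\subseteq\G$, let $P_{U}$ be the projection onto $l^{2}U$.

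\begin{lem}\label{lem local}
Suppose that $\G$ is not exact. Then there are a finite symmetric set $F\ni e$ and a number $r\in(0,1)$ with the following property. For every finite $E\subseteq\G$, there is a symmetric matrix $D$ with nonnegative entries, indexed by a finite set $X\subseteq\G$, such that $D(s,t)=0$ for $st^{-1}\notin F$ and
\[
\|D\|=1,\qquad\|P_{E\gamma}DP_{E\gamma}\|\le r\quad\text{for all }\gamma\in\G.
\]
\end{lem}

\begin{proof}
Choose a finite symmetric set $F\ni e$ and $\eps\in(0,1)$ for which Ozawa's condition fails, and put $r=1-\eps/2$. Fix $E$. For a finite set $X\subseteq\G$, let $C_{X}$ be the convex cone generated by the kernels $h(s)h(t)$, where $h\colon X\to[0,\infty)$ is supported in a right translate of $E$. Each $k\in C_{X}$ is positive definite and vanishes when $st^{-1}\notin EE^{-1}$. Put $\Omega=\{(s,t)\in X\times X\mid st^{-1}\in F\}$.

For some $X$, there is no $k\in C_{X}$ with $k\le1$ on the diagonal and $k\ge1-\eps$ on $\Omega$. Indeed, such kernels take values in $[0,1]$, and a pointwise cluster point as $X\nearrow\G$ would contradict the choice of $F$ and $\eps$.

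For this $X$, the image of $C_{X}$ under the map $k\mapsto\big(k|_{\Omega},(-k(s,s))_{s}\big)$ is disjoint from $[1-\eps,\infty)^{\Omega}\times[-1,\infty)^{X}$. Separating these two convex sets gives $w\colon\Omega\to[0,\infty)$ and $m\colon X\to[0,\infty)$, not both zero, such that
\begin{equation}\label{eq sep}
\sum_{(s,t)\in\Omega}w(s,t)k(s,t)\le\sum_{s\in X}m(s)k(s,s)\qquad(k\in C_{X})
\end{equation}
and $\sum m\le(1-\eps)\sum w$. In particular $w\ne0$. We may symmetrise $w$. After adding a small constant to $m$, we have $m>0$ and $\sum m\le r\sum w$, and \eqref{eq sep} still holds.

Let $D_{0}(s,t)=w(s,t)(m(s)m(t))^{-1/2}$ on $\Omega$, and $D_{0}(s,t)=0$ elsewhere. Testing on the vector $m^{1/2}$ gives $\|D_{0}\|\ge1/r$. If $\zeta\in l^{2}X$ is supported in $E\gamma$, then \eqref{eq sep} with $h=|\zeta|m^{-1/2}$ gives $|\langle D_{0}\zeta,\zeta\rangle|\le\|\zeta\|^{2}$. Thus $D=D_{0}/\|D_{0}\|$ is as required.
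\end{proof}

\begin{prop}\label{prop measures}
Suppose that $\G$ is not exact. Then there are $r\in(0,1)$ and finitely supported symmetric probability measures $\mu_{0},\mu_{1},\dots$ on $\G$ such that
\begin{enumerate}[(i)]
\item $\|\lambda(\mu_{i})\|\le r^{i}$ for all $i$;
\item $\|\sum_{i}c_{i}\mu_{i}\|_{\inv}\le\max_{[-1,1]}|p|$ for every complex polynomial $p(u)=\sum_{i}c_{i}u^{i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem local} to finite sets $E_{n}\nearrow\G$, obtaining matrices $D_{n}$ indexed by sets $X_{n}$. By the Perron--Frobenius theorem, there are nonnegative unit vectors $v_{n}\in l^{2}X_{n}$ with $D_{n}v_{n}=v_{n}$. The formula
\[
\mu_{i,n}(g)=\sum_{s,t\in X_{n},\ st^{-1}=g}D_{n}^{i}(s,t)v_{n}(s)v_{n}(t)
\]
defines a symmetric probability measure supported in $F^{i}$. Passing to a subsequence in $n$, we may assume that $\mu_{i,n}\to\mu_{i}$ in $l^{1}\G$ for every $i$.

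Lemma~\ref{lem inv} gives $\|\sum_{i}c_{i}\mu_{i,n}\|_{\inv}\le\|p(D_{n})\|\le\max_{[-1,1]}|p|$. By \eqref{eq l1}, this passes to the limit and proves (ii).

For (i), let $\zeta\in l^{2}\G$ have finite support $E$, and take $n$ so large that $F^{i}E\subseteq E_{n}$. For $\gamma\in\G$, define $\zeta_{\gamma}\in l^{2}X_{n}$ by $\zeta_{\gamma}(t)=v_{n}(t)\zeta(t\gamma)$. Since $\langle\lambda(st^{-1})\zeta,\zeta\rangle=\sum_{\gamma}\zeta(t\gamma)\overline{\zeta(s\gamma)}$, we have
\[
\langle\lambda(\mu_{i,n})\zeta,\zeta\rangle=\sum_{\gamma}\langle D_{n}^{i}\zeta_{\gamma},\zeta_{\gamma}\rangle,\qquad
\sum_{\gamma}\|\zeta_{\gamma}\|^{2}=\|\zeta\|^{2}.
\]
The vectors $D_{n}^{j}\zeta_{\gamma}$, for $0\le j\le i$, are supported in $E_{n}\gamma^{-1}$. Hence $\|D_{n}^{i}\zeta_{\gamma}\|\le r^{i}\|\zeta_{\gamma}\|$, and so $|\langle\lambda(\mu_{i,n})\zeta,\zeta\rangle|\le r^{i}\|\zeta\|^{2}$. Letting $n\to\infty$ proves (i), because $\lambda(\mu_{i})$ is self-adjoint.
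\end{proof}

It remains to apply a function that vanishes near $0$ and equals $1$ at $1$. This is also how Roe and Willett \cite{RW} produce ghost operators.

\begin{proof}[Proof of Theorem~\ref{thm main}]
Suppose that $\G$ is not exact, and take $r$ and $(\mu_{i})$ from Proposition~\ref{prop measures}. Choose $R$ with $r^{1/2}<R<1$. The compact set
\[
K=[-1,1]\cup\{u\in\mathbb C\mid|u|\le R\}
\]
has connected complement. Choose a continuous function $\phi$ on $K$ that vanishes on the disc $|u|\le R$ and has $\phi(1)=1$. By Mergelyan's theorem, there are polynomials $p_{k}(u)=\sum_{i}c_{k,i}u^{i}$ converging to $\phi$ uniformly on $K$. Put $\nu_{k}=\sum_{i}c_{k,i}\mu_{i}$.

By Proposition~\ref{prop measures}(ii), the sequence $(\nu_{k})$ is Cauchy for $\|\cdot\|_{\inv}$. Also $\sum_{g}\nu_{k}(g)=p_{k}(1)\to1$. Finally, Lemma~\ref{lem u}, Proposition~\ref{prop measures}(i) and the Cauchy estimates give
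\[
\|\nu_{k}\|_{u}\le2\sum_{i}|c_{k,i}|\,r^{i/2}\le\frac{2}{1-r^{1/2}/R}\,\max_{|u|\le R}|p_{k}(u)|\longrightarrow0.
\]
Proposition~\ref{prop criterion} now yields the first assertion.

As $\Cu(\G)^{\G}\subseteq L(\G)$, it follows that condition \eqref{it K} implies exactness. By \eqref{eq chain}, each of the last three conditions implies \eqref{it K}. The AP implies exactness as well. Thus all five conditions fail for non-exact groups, and for exact groups they are equivalent by Theorem~\ref{thm KU}.
\end{proof}

\section{A Group without the ITAP}

We construct a group whose Cayley graph contains infinitely many types of subgraphs of large girth, called tiles. Each vertex lies in infinitely many tiles, but a choice of base point makes the tiles disjoint after a small ball is removed from each. Summing a suitable operator over all tiles of selected types gives an invariant operator. Summing over the disjoint parts instead gives a nearby element of the uniform Roe algebra.

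\subsection{The Construction}

A \emph{labelling} of a graph by a set $\Sigma$ orients each edge and assigns to it a letter of $\Sigma$. A path is \emph{reduced} if it does not backtrack, and a labelling is \emph{reduced} if reduced paths read freely reduced words.

\begin{thm}[{Osajda \cite[Theorem 2.7 and Remark 2.8]{Osa}}]\label{thm Osa}
There are a finite set $\Sigma$, finite connected $6$-regular graphs $Y_{1},Y_{2},\dots$ with reduced labellings by $\Sigma$, and integers $\ell_{n}\ge1$, with the following property. A reduced path in $Y_{n}$ of length at least $\ell_{n}$ is the only path in $\bigsqcup_{j}Y_{j}$ with its label. The labelled graph $Y_{n}$ and the number $\ell_{n}$ can be computed from $n$.
\end{thm}

Osajda's result applies, after passing to a subsequence, to any sequence of graphs of bounded degree whose girths tend to infinity and whose diameters are at most a fixed multiple of their girths. For the statement above, take the $6$-regular graphs of \cite{LPS} and $\ell_{n}=\lceil\operatorname{girth}(Y_{n})/6\rceil$.

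Let $m_{n}$ be the number of vertices of $Y_{n}$, and set
\[
\eps_{n}=2^{-n-4}/m_{n},\qquad f(u)=\max(u-5,0).
\]
Choose a polynomial $q_{n}$, of degree $k_{n}$ say, with $|f-q_{n}|\le\eps_{n}$ on $[-6,6]$. Since free groups are residually finite, $Y_{n}$ has a finite connected \emph{normal} cover $X_{n}$ with
\begin{equation}\label{eq girth}
\operatorname{girth}(X_{n})\ge8\ell_{n}+2k_{n}.
\end{equation}
Give $X_{n}$ the labelling pulled back from $Y_{n}$, and put $\Theta=\bigsqcup_{n}X_{n}$. Covers of labelled graphs were used, for a different purpose, by Arzhantseva and Osajda \cite{AO} and in \cite{Osa}. What matters here is that the girth can be made arbitrarily large while $\ell_{n}$ and $m_{n}$ stay fixed.

Let $\F$ be the free group on $\Sigma$, and let $N$ be the normal subgroup generated by the labels of closed paths in $\Theta$. Define
\[
\Lambda=\F/N,\qquad\G=\F/[N,N].
\]
The passage from $\Lambda$ to $\G$ only serves to remove torsion. The proof below applies equally to $\Lambda$ itself.

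\begin{lem}\label{lem tf}
The group $\G$ is torsion-free, and the choices can be made so that it is recursively presented.
\end{lem}

\begin{proof}
The first assertion is classical. Suppose that $w^{j}\in[N,N]$ with $j\ge1$, and let $M=\langle w,N\rangle$. As $M/N$ is cyclic, $[N,N]\subseteq[M,M]\subseteq N$. The group $M$ is free, so $M/[M,M]$ is torsion-free, and hence $w\in[M,M]\subseteq N$. Since $N/[N,N]$ is torsion-free too, $w\in[N,N]$.

For the second assertion, take the $q_{n}$ to be Bernstein polynomials, so that $k_{n}$ is computable, and find $X_{n}$ by exhaustive search. Then $N$, and therefore $[N,N]$, is recursively enumerable.
\end{proof}

In the Cayley graphs $\Cay(\Lambda)$ and $\Cay(\G)$, we draw an edge labelled $a\in\Sigma$ from $t$ to $a^{-1}t$. Inversion identifies these with the usual Cayley graphs. With this convention, right translations are label-preserving automorphisms, and adjacency operators of subgraphs have finite width. The quotient map induces a covering
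\[
\pi\colon\Cay(\G)\to\Cay(\Lambda),
\]
whose fibres are the orbits of the abelian group $N/[N,N]$, acting freely by right translations.

\subsection{Tiles}

We use graphical small cancellation theory in the form given by Gruber \cite{Gru} and by Gruber and Sisto \cite{GS}. A \emph{piece} is a path whose label is read along two paths in $\Theta$ that are not related by a label-preserving automorphism of $\Theta$.

By Theorem~\ref{thm Osa} and the normality of the covers, we have the following.
\begin{equation}\label{eq deck}
\parbox{0.85\textwidth}{If $p$ is a reduced path in $X_{n}$ of length at least $\ell_{n}$, then every path in $\Theta$ with the same label is the image of $p$ under a deck transformation of $X_{n}\to Y_{n}$.}
\end{equation}
In view of \eqref{eq girth}, a piece contained in a simple closed path $c$ of $\Theta$ therefore has length less than $|c|/8$. This is the $Gr'(1/8)$ condition, and it gives us three standard facts.

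\begin{enumerate}[(F1)]
\item Every label-preserving map $X_{n}\to\Cay(\Lambda)$ is an isometric embedding \cite[Lemma 2.15]{GS}.
\item Every word that is trivial in $\Lambda$ is the boundary word of a \emph{$\Theta$-reduced diagram} \cite[Lemma 2.4]{GS}. This is a finite contractible planar labelled $2$-complex whose faces read simple closed paths of $\Theta$, and in which the boundaries of two faces sharing an edge have no lifts to $\Theta$ that agree on that edge. Each interior arc in the boundary of a face $\Pi$ is then a piece, so it has length less than $|\partial\Pi|/8$.
\item Such a diagram is a single vertex, or is a single face, or has at least two spurs or shells in total. This is Greendlinger's lemma, which holds for every diagram whose interior faces have at least six arcs \cite[Theorem 9.4]{MW}. Here a \emph{spur} is a vertex of valency one. A \emph{shell} is a face whose boundary consists of a subpath of the boundary cycle of the diagram, called its \emph{outer path}, followed by at most three interior arcs.
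\end{enumerate}

\begin{defn}
A \emph{tile of type $n$} is a subgraph of $\Cay(\Lambda)$ that is the image of a label-preserving map $X_{n}\to\Cay(\Lambda)$.
\end{defn}

\begin{lem}\label{lem overlap}\leavevmode
\begin{enumerate}[(i)]
\item Every vertex lies in at least one and at most $m_{n}$ tiles of type $n$.
\item If a tile of type $n$ shares a reduced path of length $\ell_{n}$ with a second tile, then the two tiles are equal and have the same type.
\end{enumerate}
\end{lem}

\begin{proof}
A label-preserving map $X_{n}\to\Cay(\Lambda)$ is determined by the image of one vertex, and this image can be prescribed arbitrarily. Composing with a deck transformation does not change the tile. Since the deck group has $m_{n}$ orbits on vertices, (i) follows. In (ii), the two maps differ by a deck transformation, by \eqref{eq deck}.
\end{proof}

Call a vertex $a$ of a tile $\tau$ an \emph{entry} of $\tau$ if there is a geodesic in $\Cay(\Lambda)$ from $e$ to $a$ that is trivial or whose last edge is not in $\tau$. The next lemma is proved by a standard diagram argument; compare the study of closest point projections in \cite{ACGH}.

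\begin{lem}\label{lem entry}
Any two entries of a tile $\tau$ of type $n$ are joined by a path in $\tau$ of length less than $\ell_{n}$.
\end{lem}

\begin{proof}
Let $a\ne b$ be entries, reached by geodesics $\alpha$ and $\beta$ as in the definition. Among all paths $\sigma$ in $\tau$ from $a$ to $b$, and all $\Theta$-reduced diagrams $\Delta$ for the label of $\alpha\sigma\beta^{-1}$, choose a pair for which $\Delta$ has the fewest edges. Map the $1$-skeleton of $\Delta$ to $\Cay(\Lambda)$ so that the boundary cycle goes to $\alpha\sigma\beta^{-1}$. We use the same names for the three parts of the boundary cycle, and call the position at which it starts the \emph{base point}. By (F1), the boundary of each face $\Pi$ maps to a simple closed path in a tile $\tau_{\Pi}$.

First, there is no spur away from the base point. There is none inside $\alpha$ or $\beta$, as these are geodesics. A spur inside $\sigma$ could be deleted, contrary to minimality. A spur at the junction of $\sigma$ with a nontrivial $\alpha$ or $\beta$ would put the last edge of that geodesic in $\tau$.

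Second, if a face $\Pi$ has an edge on $\sigma$, then $\tau_{\Pi}\ne\tau$. Otherwise we could delete this open edge and the open face, and reroute $\sigma$ around the rest of $\partial\Pi$. This would give a $\Theta$-reduced diagram with fewer edges. By Lemma~\ref{lem overlap}(ii) and \eqref{eq girth}, it follows that
\begin{equation}\label{eq short}
\text{every subpath of $\sigma$ along $\partial\Pi$ has length less than }\min(\ell_{n},|\partial\Pi|/8).
\end{equation}

At most one spur or shell has the base point as its tip or in the interior of its outer path. Hence, by (F3) and the first step, there is a face $\Pi$ such that $\partial\Pi$ consists of a subpath $Q$ of the path $\alpha\sigma\beta^{-1}$ and at most three interior arcs. This includes the case where $\Delta$ is a single face. By (F2), we have $|Q|>\frac58|\partial\Pi|$.

Suppose that $Q$ does not contain all of $\sigma$. Then $Q$ is a subpath of $\alpha\sigma$ or of $\sigma\beta^{-1}$. Its part on $\alpha$ or $\beta$ is a geodesic, so has length at most $|\partial\Pi|/2$. Its part on $\sigma$ has length less than $|\partial\Pi|/8$, by \eqref{eq short}. This contradicts $|Q|>\frac58|\partial\Pi|$. So $Q$ contains $\sigma$, and $|\sigma|<\ell_{n}$ by \eqref{eq short}.
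\end{proof}

\begin{prop}\label{prop disjoint}
There are pairwise disjoint sets of vertices $V_{\tau}\subseteq\tau$, one for each tile, with the following property. If $\tau$ has type $n$, then the vertices of $\tau$ outside $V_{\tau}$ lie in a single ball of radius $2\ell_{n}$ in $\tau$.
\end{prop}

\begin{proof}
For each $t\in\Lambda$, fix a geodesic $[e,t]$. For $\tau$ of type $n$, let $V_{\tau}$ consist of those $t$ for which $[e,t]$ has at least $\ell_{n}$ edges and its last $\ell_{n}$ edges lie in $\tau$. These sets are disjoint by Lemma~\ref{lem overlap}(ii).

If $t$ is a vertex of $\tau$ outside $V_{\tau}$, then the longest final segment of $[e,t]$ contained in $\tau$ has length less than $\ell_{n}$, and it starts at an entry of $\tau$. Now apply Lemma~\ref{lem entry}.
\end{proof}

\subsection{Invariant Operators}

For a tile $\tau$, let $D_{\tau}\in\B(l^{2}\G)$ be the adjacency operator of the $6$-regular subgraph $\pi^{-1}(\tau)$ of $\Cay(\G)$, extended by zero. Put
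\[
U_{\tau}=\pi^{-1}(V_{\tau}),\qquad D'_{\tau}=P_{U_{\tau}}D_{\tau}P_{U_{\tau}}.
\]
Both $D_{\tau}$ and $D'_{\tau}$ are self-adjoint, with norm at most $6$. The adjacency operator of a forest with degrees at most $6$ has norm at most $2\sqrt5<5$. Willett \cite{Wil} used this gap to construct ghost operators on graphs of large girth. We use it to show that the deleted ball is negligible.

\begin{lem}\label{lem perturb}
For a tile $\tau$ of type $n$, we have $\|f(D_{\tau})\|=1$ and $\|f(D_{\tau})-f(D'_{\tau})\|\le4\eps_{n}$.
\end{lem}

\begin{proof}
The abelian group $N/[N,N]$ acts freely on $\pi^{-1}(\tau)$ with finite quotient. Testing $D_{\tau}$ on the indicator functions of F\o lner sets shows that $6$ is in its spectrum. Hence $\|f(D_{\tau})\|=1$.

Let $B$ be the subgraph of $\tau$ spanned by the ball of radius $2\ell_{n}+k_{n}$ with the same centre as the ball in Proposition~\ref{prop disjoint}. By \eqref{eq girth} and (F1), $B$ is a tree, so $\pi^{-1}(B)$ is a forest. Let $A$ be the adjacency operator of this forest, and put $A'=P_{U_{\tau}}AP_{U_{\tau}}$.

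For $1\le j\le k_{n}$, the entries of $D_{\tau}^{j}-(D'_{\tau})^{j}$ count the walks of length $j$ in $\pi^{-1}(\tau)$ that visit a vertex outside $U_{\tau}$. All such walks stay in $\pi^{-1}(B)$, so they are also counted by $A^{j}-(A')^{j}$. Therefore
\[
q_{n}(D_{\tau})-q_{n}(D'_{\tau})=q_{n}(A)-q_{n}(A').
\]
Since $\|A\|,\|A'\|\le5$ and $|q_{n}|\le\eps_{n}$ on $[-5,5]$, the right hand side has norm at most $2\eps_{n}$. Replacing $q_{n}$ by $f$ on the left adds at most $2\eps_{n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm ITAP}]
In view of Lemma~\ref{lem tf}, it remains to embed $l^{\infty}$ in $\Cu(\G)^{\G}$. Let $\mathcal T_{n}$ be the set of tiles of type $n$. By Lemma~\ref{lem overlap}(i), the restriction map
\[
W_{n}\colon l^{2}\G\to\bigoplus_{\tau\in\mathcal T_{n}}l^{2}(\pi^{-1}(\tau))
\]
satisfies $\|W_{n}\|^{2}\le m_{n}$. For a bounded family of operators $z_{\tau}$ on the spaces $l^{2}(\pi^{-1}(\tau))$, extended by zero, the sum $\sum_{\tau}z_{\tau}$ thus converges strongly to $W_{n}^{*}(\bigoplus_{\tau}z_{\tau})W_{n}$, and
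\begin{equation}\label{eq sum}
\Big\|\sum_{\tau\in\mathcal T_{n}}z_{\tau}\Big\|\le m_{n}\sup_{\tau}\|z_{\tau}\|.
\end{equation}
As $f(0)=0$, we may define
\[
x_{n}=\sum_{\tau\in\mathcal T_{n}}f(D_{\tau}),\qquad y_{n}=\sum_{\tau\in\mathcal T_{n}}f(D'_{\tau}).
\]
Approximating $f$ by polynomials without constant term and using \eqref{eq sum}, we see that $x_{n},y_{n}\in\Cu(\G)$. Right translations permute the subgraphs $\pi^{-1}(\tau)$ with $\tau\in\mathcal T_{n}$, so $x_{n}\in L(\G)$. By Lemma~\ref{lem perturb} and \eqref{eq sum},
\begin{equation}\label{eq close}
\sum_{n\ge1}\|x_{n}-y_{n}\|\le\sum_{n\ge1}4m_{n}\eps_{n}=\frac14.
\end{equation}

The sets $U_{\tau}$ are pairwise disjoint as $\tau$ runs over the tiles of all types. Hence $D'=\sum_{\tau}D'_{\tau}$ is a direct sum, and it is a single operator of finite width and norm at most $6$. Given $c=(c_{n})\in l^{\infty}$, let $\hat c\in\Cu(\G)$ be the diagonal operator that equals $c_{n}$ on $U_{\tau}$ for $\tau\in\mathcal T_{n}$, and is zero elsewhere. Then
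\[
y(c)=\sum_{n}c_{n}y_{n}=\hat c\,f(D')\in\Cu(\G),
\]
where the sum converges strongly. By Lemma~\ref{lem perturb}, each $f(D'_{\tau})$ has norm between $7/8$ and $1$. Therefore $\frac78\|c\|_{\infty}\le\|y(c)\|\le\|c\|_{\infty}$.

Finally, put
\[
x(c)=y(c)+\sum_{n}c_{n}(x_{n}-y_{n}).
\]
The last series converges in norm by \eqref{eq close}, so $x(c)\in\Cu(\G)$. Also, $x(c)$ is the strong limit of the partial sums of $\sum_{n}c_{n}x_{n}$, so $x(c)\in L(\G)$. Thus $c\mapsto x(c)$ is a linear map from $l^{\infty}$ to $\Cu(\G)^{\G}$, and by \eqref{eq close} it satisfies
\[
\tfrac58\|c\|_{\infty}\le\|x(c)\|\le\tfrac54\|c\|_{\infty}.
\]
Since $\Cl(\G)$ is separable, it is a proper subalgebra of $\Cu(\G)^{\G}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor fp}]
By Higman's embedding theorem \cite{Hig}, in the torsion preserving form recorded in \cite{Chi}, every recursively presented torsion-free group embeds in a finitely presented torsion-free group. Let $G$ be such a group containing the group $\G$ of Theorem~\ref{thm ITAP}.

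Decompose $l^{2}G$ along the cosets $\G\gamma$, and identify each summand with $l^{2}\G$ by a right translation. Letting an operator on $l^{2}\G$ act on every summand defines an isometric map $\B(l^{2}\G)\to\B(l^{2}G)$. This map preserves finite width and sends $L(\G)$ into $L(G)$. Hence it embeds $\Cu(\G)^{\G}$ in $\Cu(G)^{G}$.
\end{proof}

\begin{rem}\label{rem exact}
For an exact group $G$, the algebra $\Cu(G)^{G}$ is always separable. Indeed, Ozawa's kernels give a sequence of Schur multipliers of finite width that converges to the identity of $\Cu(G)$ in the point-norm topology, and each of them maps $L(G)$ into a finite dimensional space. So an exact counterexample to the ITAP cannot be detected by non-separability. We do not know whether one exists, or whether $SL_{3}(\Z)$ has the ITAP.
\end{rem}

\end{document}
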